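\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathsf #1}}
\newcommand{\mt}[1]{{\mathtt #1}}
\newcommand{\y}{{\mathbf y}}
\DeclareMathOperator{\sd}{sd}

\title{Non-equilibrium fluctuations of gradient exclusion processes in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a central limit theorem out of equilibrium for symmetric speed-change exclusion processes of gradient type on the discrete torus, in every dimension $d\ge1$. Starting from a local equilibrium state, the density field, centered at its mean, converges in the Skorohod topology to a generalized Ornstein--Uhlenbeck process with time-dependent coefficients. For these models the result was known for $d\le3$, in a time-integrated topology. The main step is a Boltzmann--Gibbs principle with a polynomial rate, whose proof uses no bound on the global relative entropy.
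\end{abstract}

\maketitle

\section{Introduction}

The hydrodynamic limit of a conservative particle system is a law of large numbers: on the diffusive scale, the density follows the solution $u$ of a parabolic equation \cite{KL}. The corresponding central limit theorem is expected to hold in every dimension, and to be governed by the linearized equation with a conservative white noise \cite{S}.

In equilibrium this is classical \cite{BR,KL}. Away from equilibrium, it was first proved for models with a duality and for their perturbations \cite{DP,R}, and by Chang and Yau \cite{CY} for one-dimensional Ginzburg--Landau models. Jara and Menezes \cite{JM} sharpened Yau's relative entropy method \cite{Y} and treated a weakly asymmetric exclusion process in $d\le3$. The work closest to the present one is that of Landim and Sethuraman \cite{LS}. They treat gradient speed-change exclusion processes in $d\le3$, obtain convergence in $L^1(0,T;\mc H_{-\mt r})$, and single out $d\ge4$ as the most natural open question.

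The restriction on the dimension comes from the method. The arguments of \cite{JM,LS} need the entropy relative to local equilibrium to be $o(n^{d/2})$, while the best available bound in $d\ge3$ is of order $n^{d-2}$.

Our main result, Theorem \ref{t1}, removes this restriction. Three features of the statement deserve comment.

\smallskip\noindent{\it The centering.} The field is centered at the mean of the process started from local equilibrium. In $d\ge4$ this mean cannot be replaced by $u$, even for simple exclusion (Remark \ref{r1}).

\smallskip\noindent{\it The topology and the rates.} Convergence holds in $D([0,T],\mc H_{-\mt r})$, and under the general gradient condition \eqref{grad} rather than the diagonal one assumed in \cite{LS}.

\smallskip\noindent{\it The initial state.} In arbitrary dimension we allow relative entropy $o(\log n)$. For the models of \cite{LS} in $d\le3$, Theorem \ref{t2} allows $o(n^{d/2})$. It thus contains the main theorem of \cite{LS}, with a stronger topology. Theorem \ref{t2} relies on estimates of \cite{LS}; Theorem \ref{t1} does not.

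\smallskip\noindent{\it Discussion of results and outline.} The proof only examines the law of the process on finitely many small boxes at a time. In Section \ref{s5} we show that an event in such boxes which is very unlikely in local equilibrium is unlikely for the process. In Section \ref{s6} this is used to replace an observable on these boxes by polynomials in local densities at slightly earlier times. In Section \ref{s7} these polynomials are transported back to time zero along the linearized equation. The errors involve more boxes, but the polynomials they produce are smaller by a fixed power of $n$. After a number of rounds depending only on $d$, a trivial bound closes the estimate. Sections \ref{s8} and \ref{s9} conclude.

Several tools have earlier origins. Entropy bounds on nested boxes go back to Fritz \cite{F}. Lemma \ref{cutoff} is a form of the cutoff estimate of Janvresse, Landim, Quastel and Yau \cite{JLQY}, who also combine it with the spectral gap on blocks; see \cite{FGW,GY} for speed-change dynamics. The finite-dimensional approximation at each scale is in the spirit of Colding and Minicozzi \cite{CM}. Closing a hierarchy after finitely many small gains is familiar from the method of $v$-functions \cite{DP}.

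\smallskip\noindent{\it Future directions.} We do not treat non-gradient models: the gradient condition gives the factor $R^{-2}$ in \eqref{rep}, whose time integral is only logarithmic. Nor do we determine the largest admissible initial entropy in $d\ge4$.

\section{Notation and Results}

Let $\bb T_n^d=(\bb Z/n\bb Z)^d$ and $\Omega_n=\{0,1\}^{\bb T^d_n}$, and let $\tau_x$ denote translations. Fix strictly positive cylinder functions $c_1,\dots,c_d$, where $c_i$ does not depend on $\eta_0,\eta_{e_i}$. Assume that, for some cylinder functions $h_{ij}$,
\begin{equation}\label{grad}
c_i(\eta)\,[\eta_{e_i}-\eta_0]=\sum_{j=1}^d(\tau_{e_j}h_{ij}-h_{ij}).
\end{equation}
The condition is \emph{diagonal} if $h_{ij}=0$ for $i\ne j$. For a bond $b=\{x,x+e_i\}$, let $c_b=\tau_xc_i$ and $\nabla_bf=f(\eta^b)-f(\eta)$, where $\eta^b$ is obtained by exchanging the two occupation variables. The process $\eta(t)$ has generator
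\[
L=\sum_bc_b\nabla_b .
\]
Time is not accelerated, so we observe the process on $[0,Tn^2]$, with $T$ fixed.

Let $\mt p_h(\alpha)$ be the mean of $h$ under the Bernoulli measure of density $\alpha$. Set $D_i=\mt p_{c_i}$ and $\chi(\alpha)=\alpha(1-\alpha)$. Multiplying \eqref{grad} by $\sum_xx_j(\eta_x-\alpha)$ and taking expectations gives
\begin{equation}\label{GK}
\mt p_{h_{ij}}'=\delta_{ij}D_i .
\end{equation}
Let $u_0\colon\bb T^d\to(0,1)$ be of class $C^{\mt m+\beta}$, with $\mt m\ge4$ an integer and $0<\beta<1$. Let $u$ solve
\[
\partial_tu=\sum_i\partial_i(D_i(u)\,\partial_iu),\qquad u(0,\cdot)=u_0 .
\]
The solution stays bounded in $C^{\mt m+\beta}$ and away from $0$ and $1$ \cite{LSU}. Write $\rho_t(x)=u(t/n^2,x/n)$, and let $\nu_t$ be the product measure with densities $\rho_t(x)$. Denote by $\bb P_\mu$ the law of the process started from $\mu$. We abbreviate $\bb P=\bb P_{\nu_0}$, with expectation $\bb E$ and standard deviation $\sd$. Relative entropy is denoted by $H(\cdot|\cdot)$.

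\subsection*{The density fluctuation field}
Let $\mc H_{\mt r}$ be the Sobolev space of order $\mt r$ on $\bb T^d$, and set
\[
X^n_t(F)=n^{-d/2}\sum_xF(x/n)\,\big\{\eta_x(tn^2)-\bb E[\eta_x(tn^2)]\big\}.
\]
Define $\widetilde X^n_t$ in the same way, with $u(t,x/n)$ in place of the expectation. The two fields agree at $t=0$. Let $\mc A_t=\sum_iD_i(u(t,\cdot))\partial_i^2$. Let $F_s=P_{s,t}F$, $s\le t$, solve $\partial_sF_s+\mc A_sF_s=0$ with $F_t=F$.

\begin{theorem}\label{t1}
Let $d\ge1$, and let $\mu_n$ be probability measures on $\Omega_n$ such that
\begin{itemize}
\item[(a)] $H(\mu_n|\nu_0)=o(\log n)$;
\item[(b)] under $\mu_n$, $X^n_0$ converges in law in $\mc H_{-\mt r_0}$ to some $X_0$, where $d/2<\mt r_0\le\mt m$.
\end{itemize}
Let $\mt r>d+\max\{6,\mt r_0+4\}$. Then, under $\bb P_{\mu_n}$, $X^n$ converges in law in $D([0,T],\mc H_{-\mt r})$ to the mild solution of
\begin{equation}\label{spde}
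\partial_tY_t=\mc A_t^*Y_t+\sum_i\partial_i\big(\sqrt{2\chi(u)D_i(u)}\;\xi^i\big),\qquad Y_0=X_0,
\end{equation}
where $\xi$ is a $d$-dimensional space-time white noise independent of $X_0$.
\end{theorem}

\begin{theorem}\label{t2}
If $d\le3$ and \eqref{grad} is diagonal, then {\rm(a)} may be weakened to $H(\mu_n|\nu_0)=o(n^{d/2})$, and the conclusion holds for both $X^n$ and $\widetilde X^n$.
\end{theorem}

\begin{remark}\label{r1}
Take $c_i=1$, $F=\cos(2\pi x_1)$ and $u_0=\frac12+\frac14F$. Then
\[
\bb E[\widetilde X^n_t(F)]=\tfrac18\,n^{d/2}\big(e^{-4tn^2\sin^2(\pi/n)}-e^{-4\pi^2t}\big),
\]
which is of order $n^{d/2-2}$ for $t>0$. So Theorem \ref{t1} fails for $\widetilde X^n$ when $d\ge4$.
\end{remark}

\section{Sketch of the proof of Theorem \ref{t1}}

At time $s$, write $\bar\eta_x=\eta_x-\rho_s(x)$ and
\[
\Pi^h_s(x)=\tau_xh-\mt p_h(\rho_s(x))-\mt p_h'(\rho_s(x))\,\bar\eta_x .
\]
Let $a_s$ be a function on $\bb R^d/n\bb Z^d$ which solves
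\begin{equation}\label{back}
\partial_sa_s+\sum_iD_i(\rho_s)\,\partial_i^2a_s=0 .
\end{equation}
Put $\Delta_{ij}a(x)=a(x+e_i)-a(x)-a(x+e_i-e_j)+a(x-e_j)$. By \eqref{grad}, \eqref{GK} and a summation by parts,
\begin{equation}\label{drift}
(\partial_s+L)\sum_xa_s(x)\bar\eta_x=\mc R_s(a_s),
\end{equation}
where
\[
\mc R_s(a)=\sum_{x,i,j}\Delta_{ij}a(x)\,\Pi_s^{h_{ij}}(x)
+\sum_{x,i}D_i(\rho_s(x))\,(\Delta_{ii}a-\partial_i^2a)(x)\,\bar\eta_x+e_s(a).
\]
The term $e_s(a)=\sum_{x,i}a(x)(\Delta_{ii}-\partial_i^2)[\mt p_{h_{ii}}(\rho_s)](x)$ is deterministic, and $|e_s(a)|\le Cn^{-4}\sum_x|a(x)|$.

Let $\mt B_s(G)$ be $n^{2-d/2}\mc R_{sn^2}(G(\cdot/n))$ evaluated at $\eta(sn^2)$, and let $\ms M_t(F)$ be the Dynkin martingale of $\widetilde X^n_t(F)$. Set
\[
\mc M_t(F)=\int_0^td\ms M_s(P_{s,t}F),\qquad
\widetilde{\mc B}_t(F)=\int_0^t\mt B_s(P_{s,t}F)\,ds,\qquad
\mc B_t=\widetilde{\mc B}_t-\bb E[\widetilde{\mc B}_t].
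\]
Then
\begin{equation}\label{mild}
X^n_t=P_{0,t}^*X^n_0+\mc M_t+\mc B_t,\qquad
\widetilde X^n_t=P_{0,t}^*X^n_0+\mc M_t+\widetilde{\mc B}_t .
\end{equation}
The first two terms are handled by standard arguments. The next theorem shows that $\mc B$ vanishes.

\begin{theorem}[Boltzmann--Gibbs principle]\label{BG}
Let $d\ge1$ and $\gamma=1/[160d(d+2)]$. For each cylinder function $h$ there is $C$ such that, for $n$ large, $0\le s\le t\le T$ and all measurable $G\colon[0,T]\times\bb T^d_n\to[-1,1]$,
\[
\operatorname{Var}_{\bb P}\Big(\int_s^tn^{-d/2}\sum_xG(v,x)\,\Pi^h_{vn^2}(x)(\eta(vn^2))\,dv\Big)\le C\,n^{-\gamma}\,(t-s)^{3/2}.
\]
The same bound holds with $n^{-1}\bar\eta_x$ in place of $\Pi^h(x)$.
\end{theorem}

The following exponents depend only on $d$ and are fixed throughout:
\[
\epsilon=\frac1{20d},\qquad\kappa=\frac1{2d+4},\qquad N=\Big\lceil\frac{3(d+2)}{\epsilon\kappa}\Big\rceil,\qquad\delta=\frac{\epsilon}{4N}.
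\]
Note that $2(d+2)\delta\le\epsilon\kappa/4=\gamma$. Let $\ell_*=n^{3\epsilon}$. For a non-empty set of sites $\y$, let $B(\y,\ell)$ be the set of sites within sup-distance $\ell$ of $\y$. All the information on the law of the process needed for Theorem \ref{BG} is contained in the next result.

\begin{theorem}\label{loc}
For all $k,M$ there is $C$ such that the following holds for $n$ large. If $|\y|\le k$, $t\le Tn^2$, $p\ge1$, and $f\ge0$ depends only on the sites of $B(\y,\ell_*)$, then
\[
\bb E[f(\eta(t))]\le n^{C/p}\,\|f\|_{L^p(\nu_t)}+n^{-M}\,\|f\|_\infty .
\]
\end{theorem}

\section{Preliminary estimates}

From now on $n$ is large. Constants may depend on the model, on $u_0$ and $T$, and on fixed parameters such as $k,M,p$. They never depend on $n$, or on times, positions and scales.

Fix a finite set $\mc C$ of cylinder functions containing the $h_{ij}$ and the function $h$ of Theorem \ref{BG}. Let $\Gamma_b$ be the union of $b$ and the support of $c_b$. Fix an integer $\mf l\ge\operatorname{diam}\Gamma_b$ such that all functions in $\mc C$ are supported in $B(0,\mf l)$. Given $\y$, let $S_j=B(\y,j\mf l)$, and let $j(b)$ be the first $j\ge0$ such that $b$ meets $S_j$. Thus $\Gamma_b\subset S_{j(b)+1}$.

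\subsection*{Frozen measures}
Given $t$ and $\y$ with $|\y|\le k$, the \emph{frozen measure} $\nu$ is a product measure on $B(\y,n^{4\epsilon})$. On each connected component its density is a constant $\rho$, equal to one of the values of $\rho_t$ there. It is invariant under exchanges along the bonds of this set. For $|s-t|\le n^{8\epsilon}$,
\[
\sum_{x\in B(\y,n^{4\epsilon})}|\rho_s(x)-\rho|\le Cn^{4\epsilon(d+1)-1}\le n^{-1/2}.
\]
Hence $\nu$ and the marginal of $\nu_s$ are within a factor $2$ of each other. We write $\|\cdot\|_p$ for the norm of $L^p(\nu)$.

Each component has diameter $o(n)$. We view it as a subset of $\bb Z^d$, which we tile by cubes of side $r$, called \emph{$r$-blocks}. Let $\mc F_S=\sigma(\eta_x:x\in S)$ and $\mc D_S(g)=\sum_{b\subset S}\nu[(\nabla_bg)^2]$. By convexity, conditioning on $\mc F_S$ decreases both $\mc D_S(g)$ and $\mc D_S(\sqrt g)$.

Simple exclusion on a cube of side $r$ has logarithmic Sobolev constant, and hence Poincar\'e constant, at most $Cr^2$, uniformly in the number of particles \cite{CMR}. Both inequalities tensorize. So if $S$ is a union of $r$-blocks, $\mc G$ is the $\sigma$-algebra of their particle numbers, and $g$ is $\mc F_S$-measurable, then
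\begin{equation}\label{LSI}
\|g-\nu[g|\mc G]\|_2^2+\nu\Big[g^2\log\frac{g^2}{\nu[g^2|\mc G]}\Big]\le Cr^2\,\mc D_S(g).
\end{equation}

\subsection*{Local sums}
We use three kinds of sums at a site $z$, scale $\ell$ and time $s$. In all of them $x$ ranges over $B(z,\ell)$, and $\varphi,\varphi_h,g_x$ are bounded by $1$.
\begin{itemize}
\item A \emph{slow sum} is $\ell^{-d/2}\sum_x\varphi(x)\bar\eta_x$, where $\varphi$ is $\ell^{-1}$-Lipschitz on $B(z,\ell)$. It is \emph{smooth} if $\varphi(x)=\phi((x-z)/\ell)$, with $\phi$ supported in $[-1,1]^d$ and $\|\phi\|_{C^4}\le1$.
\item A \emph{fast sum} is $\ell^{-d/2}\sum_x\{\sum_{h\in\mc C}\varphi_h(x)\Pi^h_s(x)+\ell^{-1}\varphi(x)\bar\eta_x\}$.
\item A \emph{small sum} is $\ell^{-d}\sum_xg_x$, where $g_x$ is $\mc F_{B(x,\mf l)}$-measurable and $|\nu_s[g_x]|\le1/\ell$.
\end{itemize}
Let $\ell\le\ell_*$. Split the sites into boundedly many classes of independent terms and apply Hoeffding's inequality. This shows that the $L^p(\nu_s)$ norm is at most $C_p$ for slow and fast sums, and at most $C_p\ell^{-1/2}$ for small sums.

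\begin{lemma}\label{fast}
Let $W$ be a fast sum at $z\in\y$, scale $\ell\in[n^\epsilon,\ell_*]$ and time $s$, with $|s-t|\le n^{8\epsilon}$. Let $r=\lfloor\ell^{2\kappa}\rfloor$. Then $W=\sum_\Lambda W_\Lambda+W'$, the sum running over the $r$-blocks which meet $B(z,\ell)$, where $W_\Lambda$ is $\mc F_\Lambda$-measurable and
\[
\nu[W_\Lambda|\mc G]=0,\qquad|W_\Lambda|\le Cr^d\ell^{-d/2},\qquad\nu\big[e^{\ell^\kappa|W'|/C}\big]\le2 .
\]
\end{lemma}

\begin{proof}
Replace $\rho_s$ by $\rho$, at a cost $O(n^{-1/2})$. Call $x\in\Lambda$ interior if $B(x,\mf l)\subset\Lambda$. For such $x$, the variable $\pi^h_\Lambda=\nu[\Pi^h(x)|\mc G]$ is centered and does not depend on $x$. Comparing sampling with and without replacement gives $|\pi_\Lambda^h|\le C\{(m_\Lambda-\rho)^2+r^{-d}\}$, where $m_\Lambda$ is the density in $\Lambda$. Let $W_\Lambda$ be the sum of $\ell^{-d/2}\varphi_h(x)\{\Pi^h(x)-\pi^h_\Lambda\}$ over $h$ and over the interior sites of $\Lambda$ in $B(z,\ell)$.

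The variables $r^d\pi^h_\Lambda$ have uniformly exponential tails and are independent across blocks. By Bernstein's inequality, their contribution to $W'$ has exponential tails on the scale $r^{-d/2}$. There are $O(\ell^d/r)$ non-interior sites, so by Hoeffding's inequality they contribute on the scale $r^{-1/2}$. The linear term contributes on the scale $\ell^{-1}$.
\end{proof}

\subsection*{The linear equation}
Let $\mf g_R(x)=R^{-d}e^{-|x|/R}$. For $1\le R\le Cn$, the sum of $\mf g_R$ over $\bb T^d_n$ is bounded above and below by positive constants.

\begin{lemma}\label{ker}
Let $\sum_xa_t(x)\bar\eta_x$ be a smooth sum at $y$, scale $\ell\in[n^\epsilon,n^{4\epsilon}]$ and time $t$. Let $a_s$, $s\le t$, solve \eqref{back}, and set $R=R_s=(\ell^2+t-s)^{1/2}$. Then
\begin{equation}\label{gauss}
|\nabla^ia_s(x)|\le C\,\ell^{d/2}R^{-i}\,\mf g_R(x-y),\qquad0\le i\le3 .
\end{equation}
Moreover, for $n^\epsilon\le\ell'\le\ell$ there are slow sums $Z_{s,z}$ at scale $\ell$ and fast sums $W_{s,z}$ at scale $\ell'$, located at $z$, such that
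\begin{equation}\label{rep}
\begin{gathered}
\sum_xa_s(x)\bar\eta_x=C\sum_z\mf g_R(z-y)\,Z_{s,z},\\
\mc R_s(a_s)=C\,(\ell/\ell')^{d/2}R^{-2}\sum_z\mf g_R(z-y)\,W_{s,z}+e_s(a_s),
\end{gathered}
\end{equation}
and $|e_s(a_s)|\le C\ell^{d/2}n^{-4}$.
\end{lemma}

\begin{proof}
The case $i=0$ follows from the Gaussian upper bound on the fundamental solution of a uniformly parabolic equation with H\"older coefficients \cite[Section IV.13]{LSU}, applied in macroscopic variables. For $i\ge1$, rescale by $R$ the cylinder of radius $R$ around $x$ over the times $[s,(s+R^2/2)\wedge t]$, and apply the local Schauder estimate \cite[Theorem IV.10.1]{LSU}. The rescaled coefficients are uniformly regular. If the cylinder reaches time $t$, then $R^2\le2\ell^2$, and the rescaled final datum has $C^4$ norm at most $C\ell^{d/2}\mf g_R(x-y)$ there.

For \eqref{rep}, write $\sum_x=|B(0,\ell)|^{-1}\sum_z\sum_{x\in B(z,\ell)}$, or the same with $\ell'$, and use \eqref{gauss}.
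\end{proof}

\section{Local entropy production}\label{s5}

In this section we prove Theorem \ref{loc}. We condition the process on the event to be excluded, and bound the local entropy of the conditioned process.

Let $\bb Q$ be a probability measure on paths with $n^{-M}\le d\bb Q/d\bb P\le n^M$. Its marginals $q_s$ are positive and Lipschitz in $s$. If $\psi_s(\eta)$ is Lipschitz in $s$, the entropy inequality applied to the exponential martingale of $\psi$ gives
\begin{equation}\label{expm}
q_{s_2}[\psi_{s_2}]-q_{s_1}[\psi_{s_1}]\le H(\bb Q|\bb P)+\int_{s_1}^{s_2}q_s\Big[\partial_s\psi_s+\sum_bc_b\,(e^{\nabla_b\psi_s}-1)\Big]ds .
\end{equation}

Fix $t$, $\y$ and the frozen measure $\nu$. Let $f_S$ be the density with respect to $\nu$ of the marginal of $q_s$ on $S$, and let $H_S=\nu[f_S\log f_S]$. Write $f_j,H_j$ when $S=S_j$. Let $J=\lceil\ell_*n^{2\delta}\rceil$. For $\ell_*\le R\le2\ell_*n^\delta$, put $\omega_j=(1+1/R)^{-j}$, $w_j=\omega_j-\omega_{j+1}=\omega_{j+1}/R$ for $j<J$, and $w_J=\omega_J$. With $\mc E_b(g)=\frac12\nu[c_b(\nabla_bg)^2]$, define
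\[
\ms H_R(s)=\sum_{j=0}^Jw_jH_j,\qquad\ms I_R(s)=\sum_{j=0}^Jw_j\sum_{b:\,j(b)<j}\mc E_b(\sqrt{f_j}).
\]

\begin{lemma}\label{cacc}
For $0\le s_1\le s_2\le Tn^2$,
\[
\ms H_R(s_2)+\frac12\int_{s_1}^{s_2}\ms I_R\,ds\le\ms H_R(s_1)+\frac C{R^2}\int_{s_1}^{s_2}\ms H_R\,ds+C\log n .
\]
\end{lemma}

\begin{proof}
Apply \eqref{expm} to $\psi=\frac13\sum_jw_j\log f_j$, for which $q_s[\partial_s\psi]=0$. Fix a bond with $j=j(b)<J$, and set $z_i=\nabla_b\log f_i$. This vanishes for $i<j$. By convexity of the exponential,
\begin{equation}\label{conv}
3\,(e^{\nabla_b\psi}-1)\le\omega_{j+1}\,(e^{z_j/R}-1)+2\sum_{i>j}w_i\,(e^{z_i/2}-1).
\end{equation}
For $i>j$ we have $\Gamma_b\subset S_i$, so $q_s[c_b(e^{z_i/2}-1)]=-\mc E_b(\sqrt{f_i})$.

For the first term, let $g=f_{S_j\cup\Gamma_b}$. Only boundedly many sites have been added, so $g\le Cf_j$. Let $a,a'$ be the values of $g$, and $v,v'$ those of $f_j$, at $\eta$ and $\eta^b$. Label them so that $z=\log(v'/v)\ge0$. Then
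\begin{align*}
a(e^{z/R}-1)+a'(e^{-z/R}-1)&=(a-a')(1-e^{-z/R})+a\,(e^{z/R}+e^{-z/R}-2)\\
&\le(\sqrt a-\sqrt{a'})^2+2R^{-2}a\,z^2e^{z/2}\\
&\le(\sqrt a-\sqrt{a'})^2+CR^{-2}(\sqrt{v'}-\sqrt v)^2 .
\end{align*}
In the last step we used $a\le Cv$ and $z^2e^{z/2}\le4(e^{z/2}-1)^2$. Integrating, and using the triangle inequality on the last term,
\[
q_s[c_b(e^{z_j/R}-1)]\le(1+CR^{-2})\,\mc E_b(\sqrt g)+CR^{-2}\,\|\sqrt g-\sqrt{f_j}\|_2^2 .
\]
By convexity, $\mc E_b(\sqrt g)\le\mc E_b(\sqrt{f_i})$ for $i>j$. Also, $\|\sqrt g-\sqrt{f_j}\|_2^2\le H_{S_j\cup\Gamma_b}-H_j$.

Split the bonds with $j(b)=j$ into boundedly many classes, within which the sets $\Gamma_b$ are disjoint. Conditional entropy relative to a product measure is superadditive, so the differences $H_{S_j\cup\Gamma_b}-H_j$ add up to at most $C(H_{j+1}-H_j)$. Moreover, $\sum_{j<J}\omega_{j+1}(H_{j+1}-H_j)\le\ms H_R$. By \eqref{conv},
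\[
3\sum_{b:\,j(b)<J}q_s[c_b(e^{\nabla_b\psi}-1)]\le-\tfrac12\ms I_R+CR^{-2}\ms H_R .
\]
If $j(b)=J$, then $e^{\nabla_b\psi}-1\le w_Je^{z_J}$, and $q_s[e^{z_J}]\le C$ because $f_{S_J\cup b}\le Cf_J$. These bonds are negligible, since $w_J\le e^{-n^\delta/4}$. The remaining bonds do not contribute.
\end{proof}

Let $\vartheta=\min\chi(u)/12$. Fix $\phi\in C_c^\infty((0,1)^d)$ with $0\le\phi\le1$ and $\int_{[0,1]^d}(1-\phi)^2\le\vartheta$. Let $\mc Q$ be the set of cubes $\Lambda=x_\Lambda+\{0,\dots,r-1\}^d$ with $\ell_*n^{-\delta}\le r\le\ell_*n^\delta$, and set
\[
Z_\Lambda(s)=r^{-d/2}\sum_x\phi\big((x-x_\Lambda)/r\big)\,\{\eta_x(s)-\rho_s(x)\}.
\]

\begin{lemma}\label{locent}
Assume that $E_{\bb Q}[Z_\Lambda(s)^2]\le A\log n$ for all $\Lambda\in\mc Q$ and $s\le t$. Let $S=B(\y,2\ell_*)$ and $I=[(t-\ell_*^2)_+,t]$. Then
\[
\sup_{s\in I}H_S+\int_I\mc D_S(\sqrt{f_S})\,ds\le C(k,M,A)\log n .
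\]
\end{lemma}

\begin{proof}
\emph{Step 1: Unions of blocks.} Let $t-n^{8\epsilon}\le s\le t$, and let $U$ be a union of a bounded number $m$ of $r$-blocks from $\mc Q$. We claim that
\begin{equation}\label{static}
H_U\le C_0\,r^2\,\mc D_U(\sqrt{f_U})+C_m\log n,
\end{equation}
with $C_0$ independent of $m$.

Let $\zeta_\Lambda=r^{-d/2}\sum_{x\in\Lambda}(\eta_x-\rho)$. Under $\nu$, each value of $\zeta_\Lambda$ has probability at least $(r^d+1)^{-1}\exp\{-\zeta_\Lambda^2/\chi(\rho)\}$. The relative entropy of the particle numbers is therefore at most $\sum_\Lambda q_s[\zeta_\Lambda^2]/(12\vartheta)+Cm\log n$. The conditional entropy given these numbers is bounded by \eqref{LSI}.

Write $\zeta_\Lambda=Z_\Lambda+\zeta'_\Lambda+O(1)$, where $\zeta'_\Lambda$ is defined like $\zeta_\Lambda$, with weights $1-\phi$. The $\zeta'_\Lambda$ are independent under $\nu$, and Hoeffding's lemma gives $\nu[\exp\{(\zeta'_\Lambda)^2/2\vartheta\}]\le2$. By the entropy inequality,
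\[
\sum_\Lambda q_s[\zeta_\Lambda^2]\le6\vartheta\,(H_U+m)+Cm\log n .
\]
The term $H_U$ can thus be absorbed in the left-hand side, which proves \eqref{static}.

\emph{Step 2: Iteration.} Fix $\theta>0$ and $\ell_*\le R\le\ell_*n^\delta$. The ratio of the weights $w_j$ for $R$ and for $2R$ is at most $2e^{-j/4R}$. So, for a large constant $A_1$, the indices $j>A_1R$ contribute at most $\theta\,\ms H_{2R}$ to $\ms H_R$. For the other indices, $H_j\le H_U$, where $U$ is the union of the $r$-blocks which meet $B(\y,A_1R\mf l)$. We have $\mc D_U(\sqrt{f_U})\le C(A_1)\,\ms I_{2R}$ for $r\le R$. Take $r/R$ close to a small constant. Then \eqref{static} gives
\begin{equation}\label{static2}
\ms H_R\le\theta\,\ms H_{2R}+\theta R^2\,\ms I_{2R}+C_\theta\log n .
\end{equation}

Let $\mf e(R)=\sup\ms H_R+\int\ms I_R\,ds$, both taken over $[(t-R^2)_+,t]$. If $t\ge2R^2$, Lemma \ref{cacc} and Gronwall's inequality give $\mf e(R)\le C\ms H_R(s)+C\log n$ for every $s\in[t-2R^2,t-R^2]$. Averaging over $s$ and using \eqref{static2},
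\[
\mf e(R)\le C\theta\,\mf e(2R)+C_\theta\log n .
\]
If $t<2R^2$, this holds as well: start at $s=0$, where $\ms H_R(0)\le C\log n$.

Iterate $\lfloor\delta\log_2n\rfloor$ times from $R=\ell_*$, and end with the trivial bound $\mf e\le Cn^{d+2}$. For $\theta$ small we obtain $\mf e(\ell_*)\le C\log n$. This proves the lemma, because the weights of the sets $S_j$ with $S_{j-1}\supset S$ add up to at least $1/C$.
\end{proof}

The hypothesis of Lemma \ref{locent} is obtained by a continuity argument. For an event $E$, let
\[
\bb Q_E=(1-n^{-d})\,\bb P[\,\cdot\,|E]+n^{-d}\,\bb P .
\]
As $Z_\Lambda^2\le n^d$, the second term adds at most $1$ to the second moment of $Z_\Lambda$.

\begin{lemma}\label{conc}
For each $M$ there is $A$ such that, with $\bb P$-probability at least $1-n^{-M}$, $Z_\Lambda(s)^2\le A\log n$ for all $\Lambda\in\mc Q$ and $s\le Tn^2$.
\end{lemma}

\begin{proof}
Suppose that the bound fails with probability larger than $n^{-M}$. For $A$ large, it fails at time $0$ with probability at most $n^{-M}/2$, by Hoeffding's inequality. Divide time into intervals of length at most $n^{-d}$. After the first failure, with probability bounded below, no jump occurs until the end of the current interval. By a union bound, there are a time $t$, a cube $\Lambda_0$ and a sign such that
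\[
E=\Big\{\pm Z_{\Lambda_0}(t)\ge\sqrt{A\log n}-1,\ \ \sup_{s\le t}\max_\Lambda|Z_\Lambda(s)|\le\sqrt{A\log n}+2\Big\}
\]
has probability at least $n^{-M'}$, where $M'=M+2d+4$. Lemma \ref{locent} applies to $\bb Q=\bb Q_E$, at every site and at every time up to $t$.

The variable $Z_{\Lambda_0}(t)$ is a bounded multiple of a smooth sum. Let $a_s$ be the corresponding solution of \eqref{back}. By \eqref{drift},
\[
Z_{\Lambda_0}(t)=\Xi+\int_0^t\mc R_s(a_s)(\eta(s))\,ds,
\]
where $\Xi$ is the sum of the initial term and a martingale. By \eqref{gauss}, $\sum_xa_0(x)^2+\int_0^t\sum_{x,i}|a_s(x+e_i)-a_s(x)|^2ds\le C$, and the jumps of the martingale are $O(n^{-\epsilon})$. Hence $\log\bb E[e^{\lambda\Xi}]\le C_1\lambda^2$ for $|\lambda|\le\sqrt{\log n}$, with $C_1$ independent of $A$. The entropy inequality gives $|E_{\bb Q}[\Xi]|\le(M'+C_1)\sqrt{\log n}$.

For the integral, use \eqref{rep} with $\ell'=\ell_*n^{-\delta}$, and split each $W_{s,z}$ by Lemma \ref{fast}. By \eqref{LSI} and the Schwarz inequality, $|q_s[W_\Lambda]|\le Cr\|W_\Lambda\|_\infty\mc D_\Lambda(\sqrt{f_\Lambda})^{1/2}$. Sum over the blocks, note that $r^{1+d/2}\le(\ell')^{1/2}$, and apply the entropy inequality to $W'$. With $S=B(z,2\ell_*)$, this gives
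\[
|q_s[W_{s,z}]|\le C\,\big\{\ell'\,\mc D_S(\sqrt{f_S})\big\}^{1/2}+C(\ell')^{-\kappa}\,(H_S+1).
\]
By Lemma \ref{locent}, the integral of the right-hand side over a time interval of length at most $(\ell')^2$ is at most $C(\ell')^{2-\kappa}\log n$. On such an interval, $R^{-2}\mf g_R$ is bounded by a constant times its value at the left endpoint. Since $\int_0^tR_s^{-2}ds\le C\log n$,
\[
\Big|\int_0^tq_s[\mc R_s(a_s)]\,ds\Big|\le Cn^{d\delta}(\ell')^{-\kappa}\log^2n+o(1)=o(1).
\]
Thus $\sqrt{A\log n}\le(M'+C_1)\sqrt{\log n}+O(1)$. This is a contradiction for $A$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
Let $E_0\in\mc F_{B(\y,\ell_*)}$ satisfy $\bb P[\eta(t)\in E_0]>n^{-M}$. Let $E$ be the intersection of $\{\eta(t)\in E_0\}$ with the event of Lemma \ref{conc} for $M+1$. Lemma \ref{locent}, applied to $\bb Q_E$, gives $H_S\le C\log n$ at time $t$. Since $q_t[E_0]\ge1/2$, the entropy inequality yields $\nu_t[E_0]>n^{-C}$ for some $C=C(k,M)$.

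By Markov's inequality, the event $\{f>n^{C/p}\|f\|_{L^p(\nu_t)}\}$ has $\nu_t$-measure at most $n^{-C}$. Its $\bb P$-probability at time $t$ is therefore at most $n^{-M}$.
\end{proof}

\section{Multiscale analysis: reduction to polynomials}\label{s6}

Let $1\le|\y|\le k$. In the following definitions, all local sums have scale $\ell$ and time $t$, and are located at points of $\y$. A \emph{monomial} of order $k$ is a product of at most $k$ smooth sums. A \emph{residual} of order $k$ is a product of at most $k$ slow sums and exactly one fast or small sum. We call $\y$ the set of \emph{anchors}.

A \emph{family} of monomials, or of residuals, is a finite sum $Y=\sum_\alpha w_\alpha f_\alpha$ of such functions, with the same $k,\ell,t$, whose anchors $\y_\alpha$ satisfy
\begin{equation}\label{anch}
\sum_{\alpha:\,x\in\y_\alpha}|w_\alpha|\le1\qquad\text{for every site }x .
\end{equation}
In particular, $\sum_\alpha|w_\alpha|\le n^d$. Define
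\[
\ms S(k,\ell)=\sup_{t,Y}\frac{\sd(Y(\eta(t)))}{(n\ell)^{d/2}},\qquad
\overline{\ms S}(k,\ell)=\sup_{\ell\le\ell'\le\ell n^{2\delta}}\ms S(k,\ell'),
\]
where $t\le Tn^2$ and $Y$ ranges over the families of monomials of order $k$ and scale $\ell$. The goal of this section is the following estimate.

\begin{proposition}\label{dec}
For each $k$ there are $K,C$ with the following property. Let $Y$ be a family of residuals of order $k$, scale $\ell\in[n^\epsilon,n^{2\epsilon}]$ and time $t$. Then $Y(\eta(t))=Y'+Y''$, where
\[
\sd(Y')\le C(n\ell)^{d/2}\,\ell^{-\kappa/2}\,\{1+\overline{\ms S}(K,\ell)\},\qquad
\sd(Y'')\le C(n\ell)^{d/2}\,n^{(d+1)\delta}.
\]
If $t\ge\tau:=2\ell^2n^{2\delta}$, then $\bb E[Y''\,|\,\eta(s),\,s\le t-\tau]=0$.
\end{proposition}

We first prove two lemmas in equilibrium. Fix $\y,\ell,t$ and the frozen measure $\nu$. In this section $J=\lceil\ell n^{2\delta}\rceil$ and $V=S_J$. The operator $L_V=\sum_{j(b)<J}c_b\nabla_b$ is symmetric on the $\mc F_V$-measurable functions in $L^2(\nu)$. Denote its semigroup by $\ms P_s$. Let $\ms E_j=\nu[\,\cdot\,|\mc F_{S_j}]$, $\ms E_{-1}=0$, and
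\[
\|f\|_{(R)}^2=\sum_{j=0}^Je^{2j/R}\,\|(\ms E_j-\ms E_{j-1})f\|_2^2 .
\]

\begin{lemma}\label{cutoff}
For $R\ge1$ and $s\ge0$, $\|\ms P_sf\|_{(R)}\le e^{Cs/R^2}\|f\|_{(R)}$.
\end{lemma}

\begin{proof}
Let $\ms A=\sum_je^{2j/R}(\ms E_j-\ms E_{j-1})$. Fix $b$ with $j=j(b)<J$, and let $\ms E^b=\nu[\,\cdot\,|\mc F_{S_j\cup\Gamma_b}]$. The operator $L_b=c_b\nabla_b$ is bounded, symmetric and non-positive. It commutes with $\ms E_{j-1}$, with $\ms E^b$, and with $\ms E_i$ for $i>j$. It vanishes on the range of $\ms E_{j-1}$. The operator $\ms A$ is scalar on the range of $\ms E_{j+1}-\ms E^b$, and on that of $\ms E_{i+1}-\ms E_i$ for $i>j$.

Therefore, with $g=(\ms E^b-\ms E_{j-1})f$ and $g'=(\ms E^b-\ms E_j)f$,
\[
\nu[\ms Af\,L_bf]\le e^{2j/R}\big\{\nu[gL_bg]+(e^{2/R}-1)\,\nu[g'L_bg]\big\}\le CR^{-2}e^{2j/R}\|g'\|_2^2 .
\]
Expand $f$ in the orthonormal basis $\prod_{x\in A}(\eta_x-\rho)/\sqrt{\chi(\rho)}$, with coefficients $\hat f(A)$. A set $A$ occurs in $g'$ only if $A\not\subset S_j$ and $A\subset S_j\cup\Gamma_b$, and this holds for boundedly many $b$. Summing over $b$ gives $\nu[\ms Af\,L_Vf]\le CR^{-2}\|f\|_{(R)}^2$. Gronwall's inequality concludes.
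\end{proof}

Write $f^\circ=f\,\mathbf 1\{|f|\le n^\delta\}$.

\begin{lemma}\label{compact}
For each $k$ and $\theta>0$ there are $K\ge k$ and $C$ such that the following holds. Let $\ell\le R\le\ell n^\delta$, $|s-t|\le n^{8\epsilon}$ and $\|f\|_{(R)}\le1$. Then
\[
\|\ms P_{R^2}f-\pi^\circ\|_{(2R)}\le\theta
\]
for some linear combination $\pi$ of monomials of order $K$, scale $KR$, time $s$ and anchors $\y$, whose coefficients have absolute sum at most $C$.
\end{lemma}

\begin{proof}
Let $g=\ms P_{R^2}f$. By Lemma \ref{cutoff} and the spectral theorem, $\|g\|_{(R)}\le C$ and $\mc D_{S_{J-1}}(g)\le CR^{-2}$.

\emph{Step 1: Support.} Let $m=\lceil A_1R\rceil$ and $r=\lfloor R/A_2\rfloor$, for large constants $A_1,A_2$. Let $S\subset S_{2m}$ be the union of the $r$-blocks which meet $S_m$, and let $g_1=\nu[g|\mc F_S]$. Then $\|g-g_1\|_{(2R)}\le Ce^{-A_1/2}$, and we fix $A_1$ to make this at most $\theta/2$. On $\mc F_S$-measurable functions, $\|\cdot\|_{(2R)}\le e^{A_1+1}\|\cdot\|_2$. It is thus enough to approximate $g_1$ in $L^2(\nu)$, to any prescribed accuracy, by an $\mc F_S$-measurable $\pi^\circ$.

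\emph{Step 2: Degree.} Since $|\y|\le k$, there is a positive integer $\lambda\le Cm$ such that $S_{2m}$ and $S_{2m}+\lambda e_1$ are disjoint. Let $g^x$ be $g$ composed with the exchange of the sites $x$ and $x+\lambda e_1$. Writing this exchange as a product of nearest-neighbor ones,
\[
\sum_{x\in S}\|g^x-g\|_2^2\le C\lambda^2\,\mc D_{S_{J-1}}(g)\le C .
\]
For $x\in A\subset S$, let $A^x$ be obtained from $A$ by moving $x$ to $x+\lambda e_1$. The map $(A,x)\mapsto A^x$ is injective, and $\hat g(A)^2\le2\{\hat g(A)-\hat g(A^x)\}^2+2\hat g(A^x)^2$. Hence $\sum_{A\subset S}|A|\,\hat g(A)^2\le C$. So the part $g_2$ of $g_1$ of degree at most $K_1$ satisfies $\|g_1-g_2\|_2^2\le C/K_1$.

\emph{Step 3: Block densities.} By \eqref{LSI},
\[
\|g_1-\nu[g_2|\mc G]\|_2\le C/A_2+C/\sqrt{K_1}.
\]
Fix $A_2$ and $K_1$ large. The function $\nu[g_2|\mc G]$ has norm at most $1$, and is a polynomial of degree at most $K_1$ in the variables $\zeta_\Lambda=r^{-d/2}\sum_{x\in\Lambda}(\eta_x-\rho)$. These variables are independent and bounded in number, and their moments approach those of non-degenerate Gaussians. The coefficients of the polynomial are therefore bounded.

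Replace each $\zeta_\Lambda$ by $r^{-d/2}\sum_x\phi_1((x-x_\Lambda)/r)(\eta_x-\rho_s(x))$, where $\phi_1\in C_c^\infty((0,1)^d)$ is close to $1$ in $L^2$. By Hoeffding's and H\"older's inequalities, the resulting polynomial $\pi$ is as close to $\nu[g_2|\mc G]$ as we wish. For $K$ large, each new variable is a bounded multiple of a smooth sum of scale $KR$ at a point of $\y$. Finally, $\|\pi\|_4\le C$, so $\|\pi-\pi^\circ\|_2\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
Let $f$ be one residual, with anchors $\y$.

\emph{Step 1: The gain.} We claim that $\|\ms P_{\ell^2}f\|_2\le C\ell^{-\kappa}$. If $f$ contains a small sum, this follows from H\"older's inequality. Otherwise, split its fast sum by Lemma \ref{fast}, with $r=\lfloor\ell^{2\kappa}\rfloor$. In each slow factor, replace $\rho_t$ by $\rho$ and average the coefficients over the $r$-blocks. This makes the factor $\mc G$-measurable, and changes it by at most $C_p(r/\ell)^{1/2}$ in $L^p$.

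Hence $\|f-g\|_2\le C\ell^{-\kappa}$ for some $g$ which depends only on a union $S$ of $r$-blocks, and which satisfies $\nu[g|\mc G]=0$ and $\|g\|_2\le C$. By \eqref{LSI} and the spectral theorem,
\[
\|\ms P_{\ell^2}g\|_2^2=\nu[g\,\ms P_{2\ell^2}g]\le Cr\,\mc D_S(\ms P_{2\ell^2}g)^{1/2}\le C\,(r/\ell)\,\|\ms P_{\ell^2}g\|_2 .
\]
This proves the claim.

All moments of $f$ are bounded, so $\|f-f^\circ\|_2$ decays faster than any power of $n$. Let $f_0=\ms P_{\ell^2}f^\circ$. Then $\|f_0\|_2\le C\ell^{-\kappa}$, and $\|f_0\|_{(\ell)}\le C$ by Lemma \ref{cutoff}. By the Schwarz inequality, $\|f_0\|_{(2\ell)}\le C\ell^{-\kappa/2}=:\lambda_1$.

\emph{Step 2: Iteration.} Suppose that $t\ge\tau$. Fix $\theta\le2^{-d}$, to be chosen below. Set
\[
I=\lfloor\delta\log_2n\rfloor,\qquad R_i=2^i\ell,\qquad\lambda_i=\theta^{i-1}\lambda_1,\qquad t_i=t-\sum_{j=0}^iR_j^2 .
\]
Note that $t_I\ge t-\tau$. For $1\le i\le I$, Lemma \ref{compact} gives inductively
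\[
\ms P_{R_i^2}f_{i-1}=\lambda_i\pi_i^\circ+f_i,\qquad\|f_i\|_{(R_{i+1})}\le\lambda_{i+1},
\]
where $\pi_i$ has scale $KR_i$ and time $t_i$. Thanks to the truncations, $\|f_i\|_\infty\le2n^\delta$, whatever the value of $\theta$.

Let $v_s=\ms P_{t-s}f^\circ$ on $(t_0,t]$, and $v_s=\ms P_{t_{i-1}-s}f_{i-1}$ on $(t_i,t_{i-1}]$. Dynkin's formula on each of these intervals yields
\begin{equation}\label{dyn}
f^\circ(\eta(t))=\sum_{i=1}^I\lambda_i\,\pi_i^\circ(\eta(t_i))+\ms M+f_I(\eta(t_I))+\int_{t_I}^t(L-L_V)v_s(\eta(s))\,ds .
\end{equation}
Here $\ms M$ is the increment over $[t_I,t]$ of a martingale which jumps only with the bonds meeting $V$.

\emph{Step 3: Negligible terms.} Call a variable negligible if its $L^2(\bb P)$ norm is $O(n^{-d})$. Apply Theorem \ref{loc} with $p=1$ and $M=2d+1$:
\[
\bb E[f_I(\eta(t_I))^2]\le n^C\theta^{2I}+4n^{2\delta-M}.
\]
The constant $C$ does not depend on $\theta$. We fix $\theta$ so small that this term is negligible. This also fixes $K$.

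By Lemma \ref{cutoff}, $\|v_s\|_{(\ell n^\delta)}\le C$. The operator $L-L_V$ acts only on $(\ms E_J-\ms E_{J-1})v_s$, so $\|(L-L_V)v_s\|_2\le Cn^de^{-n^\delta}$. Thus $(L-L_V)v_s$, $f-f^\circ$ and $\pi_i-\pi_i^\circ$ have polynomially bounded sup norms, and $L^2(\nu)$ norms which decay faster than any power of $n$. By Theorem \ref{loc}, their $L^2(\bb P)$ norms do so too. Therefore
\[
f(\eta(t))=\sum_{i=1}^I\lambda_i\,\pi_i(\eta(t_i))+\ms M+\text{a negligible term},
\]
and \eqref{dyn} shows that $\bb E[\ms M^2]\le Cn^{2\delta}$.

\emph{Step 4: Conclusion.} Apply this to each $f_\alpha$, and let $Y''=\sum_\alpha w_\alpha\ms M_\alpha$. The variables $\ms M_\alpha$ and $\ms M_{\alpha'}$ are orthogonal unless their anchors come within distance $C\ell n^{2\delta}$. By \eqref{anch},
\[
\bb E[(Y'')^2]\le Cn^d\,(\ell n^{2\delta})^d\,n^{2\delta}.
\]
For each $i$, $\sum_\alpha w_\alpha\pi_{\alpha,i}$ is a bounded multiple of a family of monomials. Hence
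\[
\sd(Y')\le C+C\sum_{i=1}^I\lambda_i\,(nR_i)^{d/2}\,\ms S(K,KR_i).
\]
Since $\theta\le2^{-d}$, this is the bound claimed.

If $t<\tau$, take instead $v_s=\ms P_{t-s}f^\circ$ on all of $[0,t]$. As in Step 3, $f(\eta(t))=v_0(\eta(0))+\ms M$ up to a negligible term. Put both terms in $Y''$. The initial terms are bounded by $n^\delta$, and are independent for distant anchors, so the same estimate applies.
\end{proof}

\section{Multiscale analysis: a recursive bound}\label{s7}

\begin{proposition}\label{var}
For every $k$ and all large $n$, $\overline{\ms S}(k,n^\epsilon)\le3n^{(d+2)\delta}$.
\end{proposition}

\begin{proof}
By Theorem \ref{loc} with $p$ large, a slow sum of scale at most $n^{2\epsilon}$ has $L^q(\bb P)$ norm $n^{o(1)}$, for each fixed $q$. This gives the a priori bound $\ms S(k,\ell)\le n^{d+1}$ for $\ell\le n^{2\epsilon}$. We show that for each $k$ there is $K$ such that
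\begin{equation}\label{rec}
\ms S(k,\ell)\le n^{(d+2)\delta}+n^{-\epsilon\kappa/3}\;\overline{\ms S}(K,\ell),\qquad n^\epsilon\le\ell\le n^{2\epsilon}.
\end{equation}
The proposition follows by applying \eqref{rec} $N$ times, and then the a priori bound. Indeed, $N\epsilon\kappa/3\ge d+2$, the scales stay below $n^{\epsilon+2(N+1)\delta}\le n^{2\epsilon}$, and only finitely many orders occur.

\emph{Step 1: An approximate backward solution.} Consider a monomial $Z^1\cdots Z^m$ at time $t$, with factors located at $y_1,\dots,y_m$. Extend each factor to $Z^i_s=\sum_xa^i_s(x)\bar\eta_x$ as in Lemma \ref{ker}, and write $R=R_s$. For $I\subset\{1,\dots,m\}$, let
\[
Q^I_s=\sum_bc_b\prod_{i\in I}\nabla_bZ_s^i .
\]
If $|I|=2$, then $|Q_s^I|\le C\ell^dR^{-d-2}$ by \eqref{gauss}, and this has a bounded time integral. So
\[
\Psi_s(z)=\exp\Big\{\sum_{|I|=2}\Big(\int_s^t\nu_{s'}[Q^I_{s'}]\,ds'\Big)\partial_I\Big\}\,(z_1\cdots z_m),\qquad\partial_I=\prod_{i\in I}\partial_{z_i},
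\]
is a polynomial with bounded coefficients, affine in each variable. Let $v_s=\Psi_s(Z^1_s,\dots,Z^m_s)$, so that $v_t$ is the monomial. By Taylor's formula and \eqref{drift},
\begin{equation}\label{err}
(\partial_s+L)v_s=\sum_i\partial_i\Psi_s\;\mc R_s(a^i_s)+\sum_{|I|=2}\partial_I\Psi_s\,\big(Q^I_s-\nu_s[Q_s^I]\big)+\sum_{|I|\ge3}\partial_I\Psi_s\;Q^I_s .
\end{equation}

\emph{Step 2: The error is a family of residuals.} Fix $i\in I$. By \eqref{gauss}, the term of $Q^I_s$ for a bond at $x$ is at most $C\ell^{2-|I|}R^{-2}\mf g_R(x-y_i)$. Average over boxes as in Lemma \ref{ker}. The factors multiplying $\partial_I\Psi_s$ in the last two sums of \eqref{err} then take the form $CR^{-2}\sum_z\mf g_R(z-y_i)U_z$, with small sums $U_z$. The constant $e_s(a_s^i)$ has this form too.

Expand the rest of $\mc R_s(a^i_s)$, and the factors $Z^j_s$, by \eqref{rep} with $\ell'=\ell$. Then \eqref{err} becomes a sum of boundedly many terms
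\[
O(R^{-2})\sum_{(z_i)_{i\in I'}}\ \prod_{i\in I'}\mf g_R(z_i-y_i)\;f_{(z_i)},
\]
where $I'\ne\varnothing$ and $f_{(z_i)}$ is a residual of order $k$ with anchors $\{z_i\}$.

Now let $Y=\sum_\alpha w_\alpha f_\alpha$ be a family of monomials, and set $Y_s=\sum_\alpha w_\alpha v_s^\alpha$. By \eqref{anch},
\begin{equation}\label{spread}
\sum_\alpha|w_\alpha|\sum_{y\in\y_\alpha}\mf g_R(x-y)\le C\qquad\text{for all }x .
\end{equation}
Therefore $(\partial_s+L)Y_s$ is $CR^{-2}$ times a family of residuals of order $k$.

\emph{Step 3: Conclusion.} By Dynkin's formula,
\[
Y(\eta(t))=Y_0(\eta(0))+\ms M+\int_0^t(\partial_s+L)Y_s(\eta(s))\,ds .
\]
By \eqref{rep}, the variables $Z^i_s$ have $L^q(\bb P)$ norms $n^{o(1)}$, and bounded norms at $s=0$. By \eqref{gauss} and \eqref{spread}, flipping one site changes $Y_0$ by at most $C\ell^{d/2}$ in $L^2(\nu_0)$. The Efron--Stein inequality gives $\sd(Y_0(\eta(0)))\le C(n\ell)^{d/2}$.

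In the same way, $\nabla_bY_s(\eta(s))$ has $L^2(\bb P)$ norm at most $n^\delta\ell^{d/2}R^{-1}$. Since $\int_0^tR^{-2}ds\le C\log n$, we get $\bb E[\ms M^2]\le C(n\ell)^dn^{2\delta}\log n$.

For the integral, use Minkowski's inequality and Proposition \ref{dec}. Altogether,
\[
\ms S(k,\ell)\le C\log n\,\big\{n^{(d+1)\delta}+\ell^{-\kappa/2}\,\overline{\ms S}(K,\ell)\big\},
\]
which implies \eqref{rec}.
\end{proof}

\section{The Boltzmann--Gibbs principle}\label{s8}

\begin{proof}[Proof of Theorem \ref{BG}]
Let $\ell=n^\epsilon$, and denote the integrand by $\Theta_v$. Averaging over boxes shows that, in both cases of the theorem, $\Theta_v=C(n\ell)^{-d/2}\sum_zW_z$, with $W_z$ a fast sum at $z$. The sum $\sum_zW_z$ is a family of residuals. By Propositions \ref{dec} and \ref{var}, $\sd(\Theta_v)\le Cn^{(d+2)\delta}$.

If $v-v'\ge\tau/n^2$, the part $Y''$ of $\Theta_v$ is orthogonal to $\Theta_{v'}$. Hence
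\[
|\operatorname{Cov}(\Theta_v,\Theta_{v'})|\le Cn^{2(d+2)\delta}\,\big(n^{-\epsilon\kappa/2}+\mathbf 1\{|v-v'|\le\tau/n^2\}\big).
\]
Integrate over $[s,t]^2$. The indicator contributes at most $2(t-s)^{3/2}\sqrt\tau/n$. Since $\sqrt\tau/n\le n^{-\epsilon\kappa/2}$ and $2(d+2)\delta\le\epsilon\kappa/4=\gamma$, the theorem follows.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s9}

By the Schauder estimates \cite[Theorem IV.5.1]{LSU} and the identity $\partial_tP_{s,t}=P_{s,t}\mc A_t$, for integers $2\le q\le\mt m$,
\begin{equation}\label{sch}
\|P_{s,t}F\|_{C^{q+\beta}}\le C\|F\|_{C^{q+\beta}},\qquad
\|P_{s,t}F-P_{s,t'}F\|_{C^q}\le C|t-t'|\,\|F\|_{C^{q+2+\beta}} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
We examine the three terms of \eqref{mild}.

\emph{The remainder.} Theorem \ref{BG} and \eqref{sch} with $q=3$ give
\[
\bb E\big[|\mc B_t(F)-\mc B_{t'}(F)|^2\big]\le Cn^{-\gamma}\,|t-t'|^{3/2}\,\|F\|_{C^6}^2 .
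\]
By Kolmogorov's chaining argument, $\bb E[\sup_t|\mc B_t(F)|^2]\le Cn^{-\gamma}\|F\|^2_{C^6}$. Summing over the Fourier basis, $\bb E[\sup_t\|\mc B_t\|^2_{\mc H_{-\mt r}}]\le Cn^{-\gamma}$. By the entropy inequality,
\begin{equation}\label{contig}
\bb P_{\mu_n}[E]\le\frac{H(\mu_n|\nu_0)+\log2}{\log(1/\bb P[E])} .
\end{equation}
By (a), events of polynomially small $\bb P$-probability have vanishing $\bb P_{\mu_n}$-probability. So $\mc B\to0$ in probability, uniformly in time.

\emph{The initial term.} Use \eqref{sch} with $q=\max\{2,\lceil\mt r_0\rceil\}$, together with the embeddings $C^q\subset\mc H_{\mt r_0}$ and $\mc H_{\mt r}\subset C^{q+2+\beta}$. It follows that $X\mapsto(P^*_{0,t}X)_{t\le T}$ is continuous from $\mc H_{-\mt r_0}$ to $C([0,T],\mc H_{-\mt r})$. By (b), this term converges.

\emph{The martingale term.} Let $g_i=c_i\,[\eta_{e_i}-\eta_0]^2$, so that $\mt p_{g_i}=2\chi D_i$. The predictable bracket of $\ms M(F)$ has density
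\[
n^{2-d}\sum_{x,i}\tau_xg_i\,\big[F((x+e_i)/n)-F(x/n)\big]^2\le C\|F\|_{C^1}^2 .
\]
Moreover, $\mc M_t(F)=\ms M_t(F)+\int_0^t\mc M_s(\mc A_sF)\,ds$, and the integrand is bounded in $L^2$ by $C\|F\|_{C^6}$. Under any initial law, $\mc M(F)$ therefore satisfies Aldous' criterion, and $\sup_t|\mc M_t(F)|$ is bounded in $L^2$ by $C\|F\|_{C^6}$. Summing over the Fourier basis shows that $\mc M$ is tight in $D([0,T],\mc H_{-\mt r})$. Its jumps vanish, so its limit points are continuous.

A linear combination $\sum_j\mc M_{t_j}(F_j)$ is the final value of a martingale with jumps $O(n^{-1-d/2})$. In its bracket, replace $\tau_xg_i$ by its local equilibrium mean. The error is a bounded multiple of an average of small sums of scale $n^\epsilon$. By Theorem \ref{loc} it is $O(n^{-\epsilon/4})$ in $L^1(\bb P)$. By \eqref{contig}, the bracket converges in $\bb P_{\mu_n}$-probability to
\[
\int_0^T\!\!\int_{\bb T^d}\sum_i2\chi(u)D_i(u)\,\Big(\sum_{j:\,t_j\ge s}\partial_iP_{s,t_j}F_j\Big)^2dx\,ds .
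\]
The martingale central limit theorem identifies the limit of $\mc M$ as the stochastic convolution in \eqref{spde}. The same argument applies after conditioning on events determined by $\eta(0)$ whose probabilities are bounded below. So the limit is independent of $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\widehat\Pi^h_s=\Pi^h_s-\nu_s[\Pi^h_s]$ and $V_s(G,h)=\sum_xG(x/n)\widehat\Pi^h_s(x)$. For a probability measure $q=f\nu_s$, let $I_s(q)=\frac12\sum_b\nu_s[c_b(\nabla_b\sqrt f)^2]$. Let $L_s^*$ be the adjoint of $L$ in $L^2(\nu_s)$. We use three facts from \cite{LS}, valid for $d\le3$ in the diagonal case.
\begin{itemize}
\item[(i)] (Section 3.) $n^{d/2}\mt B_s(G)=\sum_iV_{sn^2}(\partial_i^2G,h_{ii})+O(n^{d-2}\|G\|_{C^4})$.
\item[(ii)] (Lemma 4.2.) $n^2(L_s^*\mathbf 1-\partial_s\log\nu_s)$ is a sum of $3d$ terms $V_s(G,h)$ with $\|G\|_{C^2}\le C$, plus a remainder whose mean under any $q$ is at most $H(q|\nu_s)+C(1+n^{d-2})$.
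\item[(iii)] (Proof of Proposition 8.1, which applies to an arbitrary density.) For each $h$ and $\theta>0$ there are $C$ and $\varkappa_n=o(n^{d/2})$ such that, for all $q$ and all $\|G\|_{C^2}\le1$,
\[
|q[V_s(G,h)]|\le\theta n^2I_s(q)+C\{H(q|\nu_s)+\varkappa_n\}.
\]
\end{itemize}
We may assume that $\varkappa_n\ge1+n^{d-2}$.

Let $\bb Q$ have a density with respect to $\bb P$ which is bounded above and below. Apply \eqref{expm} to $\psi_s=\frac12\log(dq_s/d\nu_s)$. This gives a variant of the entropy production inequality of \cite{JM}:
\[
H(q_t|\nu_t)+2\int_0^tI_s(q_s)\,ds\le3H(\bb Q|\bb P)+\int_0^tq_s[L_s^*\mathbf 1-\partial_s\log\nu_s]\,ds .
\]
By (ii), (iii) and Gronwall's inequality, the left-hand side is at most $C\{H(\bb Q|\bb P)+\varkappa_n\}$ for $t\le Tn^2$. By (i) and (iii), for $\|F\|_{C^6}\le1$ and $t\le T$,
\[
n^{d/2}\,\big|E_{\bb Q}[\widetilde{\mc B}_t(F)]\big|\le C_2\,\{H(\bb Q|\bb P)+\varkappa_n\}.
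\]
Choose $d\bb Q/d\bb P$ proportional to $\exp\{\pm n^{d/2}\widetilde{\mc B}_t(F)/C_2\}$. It follows that this exponential has $\bb P$-mean at most $e^{\varkappa_n}$.

The function $t\mapsto n^{d/2}\widetilde{\mc B}_t(F)$ is $Cn^d$-Lipschitz. Summing over a grid of $n^d$ times,
\[
\bb E\big[\exp\{n^{d/2}\sup_t|\widetilde{\mc B}_t(F)|/C_2\}\big]\le Cn^de^{\varkappa_n}.
\]
By the entropy inequality, $\bb E_{\mu_n}[\sup_t|\widetilde{\mc B}_t(F)|]\to0$, uniformly in $\|F\|_{C^6}\le1$. As $\mt r>d+6$, we may sum over the Fourier basis to get $\bb E_{\mu_n}[\sup_t\|\widetilde{\mc B}_t\|_{\mc H_{-\mt r}}]\to0$. The case $\mu_n=\nu_0$ shows that $\bb E[\widetilde{\mc B}]\to0$, so $\mc B$ vanishes as well.

The other two terms of \eqref{mild} are treated as before. The convergence of the bracket now follows from the entropy inequality, because the law of $\eta(t)$ has entropy $o(n^{d/2})$ relative to $\nu_t$ \cite[Theorem 3.3]{LS}.
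\end{proof}

\end{document}
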